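\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ql}{\mathbb{Q}_\ell}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fS}{\mathfrak{S}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title[Manin's conjecture for Fermat hypersurfaces]{On Manin's conjecture for Fermat hypersurfaces of degree $p^b+1$ at the square-root barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

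\begin{document}

\begin{abstract}
Let $k=p^b+1$ and let $q$ be a sufficiently large power of the prime $p$. We prove an asymptotic formula, with a power saving, for the number of solutions of $x_1^k+\dots+x_k^k=y_1^k+\dots+y_k^k$ in polynomials over $\F_q$ of bounded degree. More generally, we prove Manin's conjecture over $\F_q(t)$, with Peyre's constant, for the Fermat hypersurface of degree $k$ in $\PP^{2k-1}$ and all its twists over $\F_q$. For $k=3$ this gives the analogue in characteristic $2$ of Hooley's conjecture on six cubes. We deduce that sums of $k$ $k$th powers have positive density.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F\in\F_q[x_1,\dots,x_n]$ be a non-singular form of degree $k\ge 3$, and let $X\subset\PP^{n-1}$ be its zero locus. The points of $X$ over $K=\F_q(t)$ are counted by
\[
N(e)=\#\{x\in\F_q[t]^n\colon \deg x_i\le e,\ F(x)=0\}.
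\]
When $n>2k$, the circle method predicts that
\begin{equation}\label{eq:HL}
N(e)\sim \fS\, q^{(n-k)e+n-1},\qquad
\fS=\prod_v\frac{1-|v|^{-1}}{1-|v|^{k-n}}\cdot\frac{\#X(\F_v)}{|v|^{n-2}},
\end{equation}
as $e\to\infty$ with $q$ fixed. Here $v$ runs over the places of $K$, and $|v|$ is the size of the residue field $\F_v$. Write $p$ for the characteristic. For $p>k$, Lee \cite{Lee} proved \eqref{eq:HL} with $n$ exponential in $k$, and Browning--Vishe \cite{BV} treated cubic forms in $8$ variables. For the Fermat form, Sawin \cite{Sawin} developed an idea of Pugin to make $n$ linear in $k$ when $p$ and $q$ are large. Hase-Liu \cite{HL} has recently reached the whole range $n>2k$ for this form, provided that $p>(k-1)^2$ and $q$ is large.

The case $n=2k$ is known as the square-root barrier. Even square-root cancellation in every exponential sum leaves the minor arcs as large as the main term, and \eqref{eq:HL} can fail because of linear spaces. If $\lambda$ is the number of $k$-dimensional subspaces defined over $\F_q$ on which $F$ vanishes identically, the expected formula is
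\begin{equation}\label{eq:conj}
N(e)\sim \fS\, q^{ke+2k-1}+\lambda q^{k(e+1)}.
\end{equation}
For six cubes over the integers, the corresponding statement is a conjecture of Hooley \cite{Hooley86}. Hooley \cite{Hooley97} and Heath-Brown \cite{HB} obtained an upper bound that is sharp up to an $\varepsilon$ in the exponent, under hypotheses on Hasse--Weil $L$-functions. Wang \cite{Wang} obtained the asymptotic formula under further hypotheses, including the Ratios Conjectures. Over $\F_q(t)$, Glas--Hochfilzer \cite{GH} proved $N(e)\ll q^{(3+\varepsilon)e}$ for diagonal cubic forms in six variables whenever $p\neq3$. Browning--Glas--Wang \cite{BGW2} proved a weighted form of \eqref{eq:conj} for six cubes when $p>3$, again assuming the Ratios Conjecture. For a singular cubic fourfold over $\mathbb{Q}$, the barrier has been passed by Browning--Munshi--Wang \cite{BMW}.

We prove \eqref{eq:conj} unconditionally for a family of forms of unbounded degree. From now on $Q=p^b$ with $b\geq 1$, and
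\begin{equation}\label{eq:F}
k=Q+1,\qquad n=2k,\qquad F(x)=\sum_{i,j=1}^nF_{ij}x_ix_j^Q,\qquad (F_{ij})\in \mathrm{GL}_n(\F_q).
\end{equation}
This includes every non-singular diagonal form of degree $k$ in $2k$ variables over $\F_q$.

\begin{theorem}\label{thm:main}
There are $q_0$ and $\delta>0$, depending only on $k$, such that for $q\ge q_0$ and $F$ as in \eqref{eq:F} we have
\[
N(e)=\fS\, q^{ke+2k-1}+\lambda q^{k(e+1)}+O\big(q^{(k-\delta)e}\big).
\]
\end{theorem}

For the Fermat form and $\F_{Q^2}\subset\F_q$ one has $\lambda=\prod_{i=1}^k(Q^{2i-1}+1)$, which is $891$ for six cubes in characteristic $2$. The exponents $p^b+1$ lie outside the range of \cite{HL,Sawin}. Yamagishi \cite{Yam} obtained the asymptotic formula in Waring's problem for them with a number of variables linear in $k$, but on the other side of the barrier. Our method needs $q$ to be large, and we have not computed $q_0$ or $\delta$.

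Manin's conjecture, with the constant of Peyre \cite{Peyre}, concerns what is left once the linear spaces are discarded. We refer to \cite{LT} for its status in positive characteristic. Over $\overline{\F}_q$ the hypersurface $X$ contains finitely many linear spaces of projective dimension $k-1$. Let $U\subset X$ be their complement, and let $N_U(e)$ count the points of $U(K)$ which have degree $e$ as maps $\PP^1\to X$.

\begin{theorem}\label{thm:manin}
Under the hypotheses of Theorem \ref{thm:main},
\[
N_U(e)=\frac{q^{ke+n-1}}{q-1}\prod_v\Big(1-\frac1{|v|}\Big)\frac{\#X(\F_v)}{|v|^{n-2}}+O\big(q^{(k-\delta)e}\big).
\]
\end{theorem}

These hypersurfaces are the usual source of pathologies for rational curves in characteristic $p$. For example, they contain no free lines; see \cite{Cheng,Shen} for related phenomena. Theorem \ref{thm:manin} shows that their curves of large degree are nevertheless as numerous as predicted.

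A second consequence concerns sums of $k$ $k$th powers. For three cubes and $p>3$, positive density was deduced from the Ratios Conjecture in \cite{BGW1}.

\begin{theorem}\label{thm:density}
Let $q\ge q_0$ and let $e$ be sufficiently large. Among the polynomials in $\F_q[t]$ of degree at most $ke$, the proportion of the form $x_1^k+\dots+x_k^k$ with $\deg x_i\le e$ is at least $(1+O_k(q^{2-k}))^{-1}$.
\end{theorem}

\subsection*{Outline}
The minor arcs count points on an open part of the incidence hypersurface $\alpha(F(x))=0$, where $\alpha$ is a linear functional on polynomials of degree at most $ke$. The theorem of Hooley and Katz \cite{HK} estimates point counts in terms of the dimension of a singular locus, but here that locus is too large. In Section \ref{sec:coh} we use Artin's vanishing theorem to show that singularities may be ignored if they lie over a small set of $x$ \emph{or} over a small set of $\alpha$.

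Three kinds of singularities must then be dealt with. The first comes from solutions that are far from free. We show in Section \ref{sec:sing} that these form a small set, using the estimates of Section \ref{sec:mean} and the fact that $Q$th powers have zero derivative. The second comes from solutions whose coordinates have a common factor. Most of these singularities disappear after a purely inseparable change of variables, and so are invisible to \'etale cohomology. The third comes from the linear spaces, which we blow up in Section \ref{sec:linear}. Theorem \ref{thm:main} is assembled in Section \ref{sec:circle}, and the other two theorems are deduced in Section \ref{sec:appl}.

\subsection*{Conventions}
Dimensions and cohomology groups are taken over $\F=\overline{\F}_q$, and $\ell\ne p$ is a prime. In bounds for dimensions and cohomological degrees, the terms $O(1)$ and $o(e)$ depend only on $k$. In the error terms of Theorems \ref{thm:main} and \ref{thm:manin} the implied constants may also depend on $q$. We always take $e$ to be large in terms of $k$.

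\section{Function field background}\label{sec:back}

Let $V_a$ be the space of binary forms of degree $a$ over $\F$, and put $V=V_e$. We identify $V_a$ with the polynomials of degree at most $a$, and set
\[
Z_e=\{x\in V^n\colon F(x)=0\}.
\]
For a vector $x$ we write $x^{(Q)}$ for the vector of $Q$th powers of its coordinates.

\medskip\noindent\textbf{Hermitian forms.}
By Lang's theorem there are coordinates over $\F$ in which $F(x)=x\cdot x^{(Q)}$. Let $\Omega\supset\F$ be a field and let $W\subset\Omega^n$ be a $k$-dimensional subspace with $W\cdot W^{(Q)}=0$. Then $W^{(Q)}=W^\perp$, and hence $W^{(Q^2)}=W$. So $W$ is defined over $\F_{Q^2}$ in these coordinates.

In particular, the set $\Upsilon$ of $k$-dimensional subspaces $L\subset\F^n$ on which $F$ vanishes is finite. We call $x\in Z_e$ \emph{linear} if $x\in L\otimes V$ for some $L\in\Upsilon$. By Witt's theorem for Hermitian forms over $\F_{Q^2}$, each $L\in\Upsilon$ admits coordinates $x=(f,y)$, with $f$ and $y$ of length $k$, such that
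\begin{equation}\label{eq:hyp}
F(x)=y\cdot f^{(Q)}+f\cdot y^{(Q)},\qquad L=\{y=0\}.
\end{equation}

\medskip\noindent\textbf{Syzygies.}
Let $x\in V^m$ be non-zero. Write $x=z_xx'$, where $z_x$ is a greatest common divisor of the coordinates, and put $d_x=\deg z_x$. We call $x$ \emph{primitive} if $d_x=0$. The kernel of $x\colon\cO^m\to\cO(e)$ on $\PP^1$ is $\bigoplus_{i<m}\cO(-a_i)$, where
\[
0\le a_1\le\dots\le a_{m-1},\qquad \sum_i a_i=e-d_x.
\]
Thus the syzygies of $x$ have a basis $\sigma_i\in V_{a_i}^m$, and these vectors are linearly independent at every point of $\PP^1$. Frobenius is flat, so the $\sigma_i^{(Q)}$ are a basis for the syzygies of $x^{(Q)}$. This observation also underlies \cite{Cheng,Shen}. Taking cohomology gives, for $a\geq0$,
\begin{align}
\textstyle\sum_u x_uV_a=z_xV_{e-d_x+a}&\iff a\ge a_{m-1}-1,\label{eq:syz1}\\
\textstyle\sum_u x_u^QV_a=z_x^QV_{Q(e-d_x)+a}&\iff a\ge Qa_{m-1}-1.\label{eq:syz2}
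\end{align}
For $\eta>0$ we say that $x\in V^n\setminus\{0\}$ is \emph{$\eta$-free} if $a_{n-1}\le(1/Q-\eta)e$.

\medskip\noindent\textbf{Functionals.}
A non-zero form $r$ \emph{kills} $\phi\in V_N^*$ if $\phi(rV_{N-\deg r})=0$. By Sylvester's theorem \cite[Theorem 1.44]{IK}, the ideal of forms killing a non-zero $\phi$ is generated by two coprime forms whose degrees sum to $N+2$. This has the following consequences.

\begin{lemma}\label{lem:syl}
Let $\phi\in V_N^*$, and let $r_\phi$ be a form of least degree that kills $\phi$.
\begin{enumerate}
\item If the pairing $(u,u')\mapsto\phi(uu')$ on $V_a\times V_{N-a}$ has rank $\rho\le\min(a,N-a)$, then $\deg r_\phi=\rho$.
\item Every form of degree at most $N+1-\deg r_\phi$ that kills $\phi$ is a multiple of $r_\phi$.
\end{enumerate}
\end{lemma}

Suppose that $\alpha\in V_{ke}^*$ is killed by $r^Q$, with $\deg r\le e$. Then $\alpha=\sum_P\alpha_P$, where $P$ runs over the zeros of $r$ and $\alpha_P$ is killed by the part of $r^Q$ supported at $P$. Let $P$ be a simple zero, and dehomogenise all forms using an affine coordinate $t$ that vanishes at $P$. Then $\alpha_P$ is a functional on $\F[t]/(t^Q)$, so that
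\begin{equation}\label{eq:local}
\alpha_P(u\,w^Q)=w(P)^Q\alpha_P(u)
\end{equation}
for all polynomials $u$ and $w$.

\section{Mean value estimates}\label{sec:mean}

The first lemma is proved by the simplest form of Wooley's efficient congruencing \cite{Wooley}. We give the argument because we need it uniformly for all subspaces.

\begin{lemma}\label{lem:mean}
For every subspace $S\subset V$ we have $\dim(Z_e\cap S^n)\le k\dim S+o(e)$.
\end{lemma}

\begin{proof}
Let $q'$ be any power of $p$, and let $A\subset\F_{q'}[t]$ be an $\F_{q'}$-space of polynomials of degree at most $e$. Let $A_a$ consist of the multiples of $t^a$ in $A$. For $\xi\in A$ put
\[
T_{a,\xi}=|A_a|^{-1/2}\sum_{x\in\xi+A_a}\chi(x^k)\beta(x),\qquad J(A)=\EE|T_{0,0}|^{2k+2}.
\]
Here $\EE$ averages over all pairs of additive characters $\chi,\beta$ of the polynomials of degree at most $ke$. The expression $(x+\xi)^k-x^k-\xi^k$ is additive in $x$. Hence the joint distribution of the $|T_{a,\xi}|$ is unchanged when all the $\xi$ are translated by one element of $A$.

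Fix $\varepsilon>0$. We claim that
\begin{equation}\label{eq:J}
J(A)\le\Psi(e):=q'^{\,\varepsilon e+C}
\end{equation}
for some $C=C(k,\varepsilon)$. Let $\nu$ and $m$ be integers that are large in terms of $k$ and $\varepsilon$. Put $c_{-1}=\nu$ and $c_j=(k^j+1)\nu$ for $j\ge0$. For a suitable $C$ the claim is trivial when $e\le c_m$, and for larger $e$ we use induction. Dividing by $t^a$ then gives $J(A_a)\le\Psi(e-a)$ for $1\le a\le c_m$. For $\nu\le a,c\le c_m$ set
\[
I(a,c)=\max_{\xi\in A\setminus A_\nu}\EE|T_{a,\xi}|^2|T_{c,0}|^{2k},
\]
with $I(a,c)=0$ if $A=A_\nu$. H\"older's inequality gives $I(a,c)\le\Psi(e)$.

Split $T_{0,0}$ into at most $q'^{\,\nu}$ sums over cosets of $A_\nu$. Either the total is at most twice the largest of these in absolute value, or a second one is at least $q'^{\,-\nu}$ times the largest. In the latter case we split the largest sum further into cosets of $A_{2\nu}$. This yields
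\begin{equation}\label{eq:broad}
J(A)\le 4^{k+1}J(A_\nu)+q'^{\,O(\nu)}I(c_{-1},c_0).
\end{equation}

By orthogonality, the mean value in $I(a,c)$ counts solutions of a pair of equations. One of them forces the two variables $x,\tilde x\in\xi+A_a$ to satisfy $x^k\equiv\tilde x^k\bmod t^{kc}$. Since $p\nmid k$, the quotient $(x^k-\tilde x^k)/(x-\tilde x)$ has the same $t$-adic valuation as $\xi^Q$. Hence $x\equiv\tilde x\bmod t^{kc-Q\nu}$. As $kc_j-Q\nu=c_{j+1}$, this gives the first inequality in
\[
I(c_{j-1},c_j)\le I(c_{j+1},c_j)\le I(c_j,c_{j+1})^{1/k}J(A_{c_j})^{1-1/k}.
\]
The second is H\"older's inequality. Iterating for $0\le j<m$, we find that $I(c_{-1},c_0)\le\Psi(e)q'^{\,-\varepsilon m\nu/2}$. Both terms of \eqref{eq:broad} are therefore at most $\Psi(e)/2$, which proves \eqref{eq:J}.

For fixed $\chi$, let $R$ be the radical of the pairing $\chi(x^Qh+xh^Q)$ on $A$. Differencing once shows that $|T_{0,0}|^2\in\{0,|R|\}$, and the mean of $|T_{0,0}|^2$ over $\beta$ is $1$. Thus $J(A)=\EE|R|^k$. Taking $\beta$ trivial, we see that $x_1^k+\dots+x_n^k=0$ has at most $|A|^kJ(A)$ solutions in $A^n$. Now take $A=S(\F_{q'})$ and let $q'\to\infty$. The Lang--Weil estimate gives $\dim(Z_e\cap S^n)\le k\dim S+\varepsilon e+C$.
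\end{proof}

For $f\in V^k$ let $M_f\colon V^k\to V_{ke}$ be the map $y\mapsto y\cdot f^{(Q)}$. If $f\ne0$ has syzygy degrees $a_1,\dots,a_Q$, put
\[
\Delta(f)=Qd_f+\sum_{i<j}(a_j-a_i).
\]

\begin{lemma}\label{lem:bil}
The set of $f$ with $\Delta(f)=\Delta$ has dimension at most $ke-\Delta+O(1)$. For such $f$, the kernel and cokernel of $M_f$ have dimension at most $\Delta+O(1)$. Consequently the sets $\{(f,y)\colon M_fy=0\}$ and $\{(f,\alpha)\colon\alpha\circ M_f=0\}$ have dimension at most $ke+O(1)$.
\end{lemma}

\begin{proof}
Identifying $\bigwedge^Q\F^k$ with $\F^k$, we may write $f=z_f\,\sigma_1\wedge\dots\wedge\sigma_Q$. The tuple $(z_f,\sigma_1,\dots,\sigma_Q)$ depends on $ke-Qd_f+O(1)$ parameters. Adding multiples of $\sigma_i$ to $\sigma_j$ for $i<j$ does not change $f$, which gives the first claim. The kernel of $M_f$ has dimension $\sum_i\max(0,e-Qa_i+1)$, and $e-Qa_i=d_f+\sum_j(a_j-a_i)$. The dimension of the cokernel is smaller by $k-1$.
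\end{proof}

For $x\in V^n$ let $c(x)$ be the codimension of $\sum_ux_u^QV$ in $V_{ke}$.

\begin{lemma}\label{lem:corank}
The set of $x\in Z_e$ with $c(x)=c$ has dimension at most $ke-c+o(e)$.
\end{lemma}

\begin{proof}
For $\alpha\in V_{ke}^*$, the set $S_\alpha=\{u\in V\colon\alpha(u^QV)=0\}$ is a subspace. By Lemma \ref{lem:bil}, the pairs $(f,\alpha)$ with $f\in S_\alpha^k$ form a set of dimension at most $ke+O(1)$. Comparing fibres over $\alpha$ by means of Lemma \ref{lem:mean}, we see that the pairs $(x,\alpha)$ with $x\in Z_e\cap S_\alpha^n$ form a set of dimension at most $ke+o(e)$. The fibre of this set over $x$ has dimension $c(x)$.
\end{proof}

\section{Cohomological estimates}\label{sec:coh}

We say that a constructible $\Ql$-complex has \emph{level at most $M$} if, for every $i$, its $i$th cohomology sheaf has support of dimension at most $M-i$. This property is preserved by restriction to locally closed subsets. By Artin's theorem \cite[Th\'eor\`eme 4.1.1]{BBD}, it is also preserved by $Rh_*$ when $h$ is affine. If $\cK$ has level at most $M$ on a variety $S$, the hypercohomology spectral sequence gives
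\begin{equation}\label{eq:level}
H^i_c(S,\cK)=0\qquad\text{for }i>M+\dim S.
\end{equation}

\begin{lemma}\label{lem:two}
Let $Y_1,Y_2$ be projective varieties with non-empty closed subsets $B_1,B_2$. Let $h\colon W\to Y_1\times Y_2$ be a morphism from an affine variety, and let $\cK$ have level at most $M$ on $W$. Then
\[
H^i_c\big((Y_1\setminus B_1)\times(Y_2\setminus B_2),Rh_*\cK\big)=0\qquad\text{for }i>M+\dim B_1+\dim B_2+2.
\]
\end{lemma}

\begin{proof}
The maps from $W$ to $Y_1\times Y_2$, to $Y_1$, to $Y_2$ and to a point are all affine. So the four direct images of $\cK$ have level at most $M$. By proper base change and \eqref{eq:level}, the cohomology of $Rh_*\cK$ on each of
\[
Y_1\times Y_2,\qquad B_1\times Y_2,\qquad Y_1\times B_2,\qquad B_1\times B_2
\]
vanishes above degree $M+\dim B_1+\dim B_2$. Now apply the excision sequence in each factor.
\end{proof}

Cohomological vanishing gives estimates over $\F_{q^\nu}$ as $\nu\to\infty$. To return to $\F_q$ we use the next lemma. Call a sequence indexed by $\nu\ge1$ \emph{admissible} if it has the form $\sum_i\pm\omega_i^\nu$, with $\omega_i\in\mathbb{C}$ and at most $\exp(O(e))$ terms. Bounded sums and products of admissible sequences are admissible.

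\begin{lemma}\label{lem:transfer}
If $W$ is defined over $\F_q$ by $O(e)$ equations of degree $O(1)$ in $O(e)$ variables, then $\#W(\F_{q^\nu})$ is admissible. If $s_\nu$ is admissible and $s_\nu q^{-\nu\theta}$ is bounded, then $|s_1|\le\exp(O(e))q^\theta$.
\end{lemma}

\begin{proof}
For a variety in $\A^N$ defined by $r$ equations of degree at most $d$, Katz \cite[Theorem 12]{Katz} bounds the sum of the compactly supported Betti numbers by $3(d+2)^{N+r}$. The first claim follows from the trace formula. For the second, cancel equal terms of opposite sign. The series $\sum s_\nu u^\nu$ has no pole in $|u|<q^{-\theta}$, so every remaining $\omega_i$ satisfies $|\omega_i|\le q^\theta$.
\end{proof}

\section{Singular points on the incidence hypersurface}\label{sec:sing}

\subsection{Solutions that are not free}
The argument below is in the spirit of the Grauert--M\"ulich theorem, which is applied to non-free curves in characteristic $0$ in \cite{LRT}.

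\begin{lemma}\label{lem:free}
There is $\eta>0$ such that the primitive $x\in Z_e$ which are neither linear nor $\eta$-free form a set of dimension at most $(k-\eta)e$.
\end{lemma}

\begin{proof}
We take $F(x)=x\cdot x^{(Q)}$. Suppose that the lemma is false. Then, along a sequence $e\to\infty$, there are irreducible locally closed sets $T\subset Z_e$ of primitive non-linear solutions, on which the $a_i$ are constant, with
\[
\dim T\ge ke-o(e),\qquad a_{n-1}\ge e/Q-o(e).
\]
On $T$ we have $c(x)=\sum_i\max(0,Qa_i-e-1)$, and this is $o(e)$ by Lemma \ref{lem:corank}. Hence $a_{n-1}=e/Q+o(e)$. Pass to a subsequence along which every $a_i/e$ converges, and let $n-w$ be the number of limits smaller than $1/Q$. Since $\sum a_i=e$, we have $2\le w\le k$ and
\begin{equation}\label{eq:H}
H:=a_1+\dots+a_{n-w}=(k-w)e/Q+o(e).
\end{equation}
The quotient of $\cO^n$ by the subbundle spanned by $\sigma_1,\dots,\sigma_{n-w}$ is $\bigoplus_{s\le w}\cO(h_s)$, with $h_1\ge\dots\ge h_w\ge0$ and $\sum h_s=H$. After shrinking $T$, the $h_s$ are constant. We obtain an exact sequence
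\begin{equation}\label{eq:seq}
0\to\bigoplus_{j>n-w}\cO(-a_j)\to\bigoplus_{s\le w}\cO(h_s)\xrightarrow{(b_s)}\cO(e)\to0,
\end{equation}
and an expression $x=\sum_sb_sv_s$ with $b_s\in V_{e-h_s}$. The vectors $v_s\in V_{h_s}^n$ are linearly independent over $\F(t)$.

\emph{Step 1: we have $w<k$.} If $w=k$, then $H=o(e)$, and the $v_s$ depend on $o(e)$ parameters. The products $v_s\cdot v_{s'}^{(Q)}$ do not all vanish, since otherwise $x$ would be linear by Section \ref{sec:back}. So $F(x)=0$ is a non-trivial polynomial equation in $b_1,\dots,b_k$ over $\F(t)$. By the Schwartz--Zippel lemma, its solutions in polynomials of degree at most $e$ form a set of dimension at most $(k-1)(e+1)$. This contradicts $\dim T\ge ke-o(e)$.

\emph{Step 2: an ideal membership.} Fix a smooth point $x\in T$, and put $\nu_{il}=\sigma_i\cdot\sigma_l^{(Q)}$ for $i,l\le n-w$. We claim that there is a non-zero form $r$ of degree $o(e)$ with
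\begin{equation}\label{eq:ideal}
r\nu_{il}\in(b_1,\dots,b_w)\qquad\text{for all }i,l.
\end{equation}
The connecting homomorphisms of \eqref{eq:seq} are given by functionals $\epsilon_j\in V^*_{e+a_j-2}$, for $j>n-w$. A form lies in $(b_1,\dots,b_w)$ exactly when every $\epsilon_j$ vanishes on its multiples.

The tangent space to $T$ at $x$ lies in $\{\dot x\colon\dot x\cdot x^{(Q)}=0\}$. The latter space has dimension $ke+c(x)+O(1)$, so the tangent space has codimension $o(e)$ in it. Hence $\dot x=\gamma\sigma_l^{(Q)}$ is tangent to $T$ for all $\gamma$ in a subspace of $V_{e-Qa_l}$ of codimension $o(e)$.

The syzygies of any given degree form a vector bundle over $T$. Extending $\sigma_i$ to a local section and differentiating $\sigma_i\cdot x=0$, we obtain
\[
\gamma\nu_{il}=\sigma_i\cdot\dot x\in(x_1,\dots,x_n)\subset(b_1,\dots,b_w).
\]
Therefore the pairing $(\gamma,\theta)\mapsto\epsilon_j(\gamma\theta\nu_{il})$ on $V_{e-Qa_l}\times V_{a_j-a_i-2}$ has rank $o(e)$. Both of these degrees are $\gg e$, by the definition of $w$. By Lemma \ref{lem:syl}, the functional $\epsilon_j(\nu_{il}\,\cdot\,)$ is killed by a form of degree $o(e)$. The product $r$ of these forms over all $i,j,l$ satisfies \eqref{eq:ideal}.

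\emph{Step 3: minors.} The $\sigma_i$ are linearly independent at every point of $\PP^1$. So the matrix $(\nu_{il})$ has rank at least $n-2w=2(k-w)$ everywhere.

Since $e-h_1\ge e/Q-o(e)$, there is a point $P$ at which $b_1$ vanishes to higher order than $r$. If $\deg r+a_i+Qa_l<e-h_2$, then \eqref{eq:ideal} forces $b_1\mid r\nu_{il}$, and so $\nu_{il}(P)=0$. Take a minor of size $2(k-w)$ that does not vanish at $P$, with rows $I$ and columns $J$. Some term in its expansion does not vanish at $P$, whence
\begin{equation}\label{eq:minor}
2(k-w)(e-h_2)-o(e)\le\sum_{i\in I}a_i+Q\sum_{l\in J}a_l\le kH.
\end{equation}
By \eqref{eq:H} and Step 1, this gives $h_2\ge(Q-1)e/(2Q)-o(e)$. But $h_1+h_2\le H$. It follows that $w=2$, and that $h_1$ and $h_2$ both equal $(Q-1)e/(2Q)+o(e)$.

Now \eqref{eq:ideal} shows that $\nu_{il}=0$ unless $a_i+Qa_l\ge ke/(2Q)-o(e)$. This has two consequences. First, \eqref{eq:minor} holds for every minor of size $n-4$ that is not identically zero. Its two outer terms agree up to $o(e)$, so the two rows and two columns omitted by such a minor have $a_i=o(e)$. Secondly, every column with $a_l=o(e)$ vanishes, because $a_i\le e/Q$ and $k>2$. The matrix has size $n-2$ and rank at least $n-4$, so there are at most two such indices.

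Thus exactly one minor of size $n-4$ is not identically zero. Its degree is $kH+o(e)>0$, so it vanishes at some point of $\PP^1$. At that point the rank is less than $n-4$, which is a contradiction.
\end{proof}

\subsection{Solutions with a common factor}
Take coordinates $x=(f,y)$ as in \eqref{eq:hyp}. On the affine space of triples $(x,\alpha,\tau)\in V^n\times V_{ke}^*\times\A^1$, define
\begin{equation}\label{eq:G}
g_0=\alpha(y\cdot f^{(Q)}),\qquad g_1=\alpha(f\cdot y^{(Q)}),\qquad G=g_0+\tau^{Q-1}g_1.
\end{equation}
Then $\alpha(F(f,\tau y))=\tau G$. We need $\tau=1$ in this section and $\tau=0$ in Section \ref{sec:linear}.

Call a zero of $G$ \emph{mild} if the strict henselisation there has a finite radicial surjection onto that of a smooth variety, to which $G$ and $\tau$ descend as functions with independent differentials. Such a map does not change the \'etale site. So at a mild point we may compute local cohomology as if $G$ and $\tau$ were coordinates.

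\begin{lemma}\label{lem:mild}
Let $(x,\alpha,\tau)$ be a zero of $G$ that is not mild, with $x$ being $\eta$-free and $\tau\in\{0,1\}$. Suppose that $\alpha$ is killed by $r^Q$, where $z_x\mid r$ and $\deg r\le\eta e/3$. If $P$ is a simple zero of both $z_x$ and $r$, then
\begin{equation}\label{eq:mild}
\alpha_P(\tau f,y)\in\F\cdot x'(P)^{(Q^2)},
\end{equation}
where $\alpha_P$ is applied to each coordinate.
\end{lemma}

\begin{proof}
We assume that \eqref{eq:mild} fails and show that the point is mild. Write $x_0=z_{x_0}x'$ for the given vector, and let $x,\alpha,\tau$ vary. Let $R$ be the strict henselisation at the given point. Let $R'\subset R$ be the strict henselisation of the ring generated by $\tau$, the coordinates of $\alpha$, and the $Q$th powers of the coordinates of $x$.

\emph{Step 1: an approximate syzygy.} Write $z_{x_0}=\pi z_0$, where $\pi$ is a linear form vanishing at $P$. Put $m=\deg z_0$ and $a=\lfloor e/Q\rfloor-\deg r$, so that $a-m\ge a_{n-1}$. Choose $c\in\F^n$ with $c\cdot x'$ coprime to $z_{x_0}$. By Hensel's lemma $c\cdot x=zu$, where the forms $z,u$ depend only on $x$ and specialise to $z_0$ and $\pi\,c\cdot x'$. A similar factorisation is used in \cite{Drinfeld}. Consider the map
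\[
V_a\oplus V_{a-m}^n\to V_{e+a-m},\qquad(\theta,\rho)\mapsto\theta u+\rho\cdot x.
\]
By \eqref{eq:syz1}, its image at $x_0$ is
\[
\pi\big((c\cdot x')V_a+z_0V_{e+a-2m-1}\big)=\pi V_{e+a-m-1}.
\]
Fix $\omega\in V_{e+a-m}$ with $\omega(P)\ne0$. The map is surjective modulo $\F\omega$. So for any syzygy $\rho_0\in V_{a-m}^n$ of $x_0$, the pair $(0,\rho_0)$ extends to a pair $(\theta,\rho)$, depending only on $x$, whose image is a scalar multiple $\kappa\omega$. Then $\sigma=\theta c+z\rho$ satisfies
\[
\sigma\cdot x=\kappa z\omega.
\]
At $x_0$ we have $\sigma(P)=z_0(P)\rho_0(P)$, and this can be any vector orthogonal to $x'(P)$. Since \eqref{eq:mild} fails, we may arrange that at the given point
\begin{equation}\label{eq:nonzero}
\alpha_P(\tau f,y)\cdot\sigma(P)^{(Q^2)}\ne0.
\end{equation}

\emph{Step 2: a vector field.} We seek a form $\gamma=(r/\pi)^Q\gamma_1$ of degree $e-Qa$ such that
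\[
\alpha(\gamma z^Q\omega^Q)=0.
\]
Here $\deg\gamma_1\ge Q$, and this is a linear equation for $\gamma_1$ with coefficients in $R'$. By \eqref{eq:local}, at the given point it reads $\alpha_P(\gamma_1)=0$. Now $x_0$ vanishes at $P$, so \eqref{eq:nonzero} shows that $\alpha_P$ is not a multiple of evaluation at $P$. Hence the equation has a unit coefficient, and it has a solution over $R'$ for which $\gamma(P)$ is a unit.

Write $\sigma=(\sigma_f,\sigma_y)$ and define $v=(\gamma\sigma_y^{(Q)},\tau^{Q-1}\gamma\sigma_f^{(Q)})\in V^n\otimes R'$. The derivative of $G$ in the direction $v$ is
\[
\tau^{Q-1}\alpha\big(\gamma(\sigma\cdot x)^Q\big)=0.
\]
Let $v_0$ be the value of $v$ at the given point, and restrict $G$ to the line $x=x_0+sv_0$, keeping $\alpha$ and $\tau$ fixed. We obtain $Cs^Q+O(s^{Q+1})$, where by \eqref{eq:local} and \eqref{eq:nonzero}
\[
C=\alpha\big(\gamma^Q(\tau f,y)\cdot\sigma^{(Q^2)}\big)=\gamma(P)^Q\,\alpha_P(\tau f,y)\cdot\sigma(P)^{(Q^2)}\ne0.
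\]

\emph{Step 3: descent.} In particular $v_0\neq0$. Choose affine coordinates $\xi_i$ on $V^n$, centred at $x_0$, such that the component $v_1$ is a unit. Put $\xi_i'=\xi_i-(v_i/v_1)\xi_1$ for $i\ge2$, and let $R''=R'[\xi_2',\xi_3',\dots]$. The functions $\xi_1^Q,\xi_i'^{\,Q},\alpha,\tau$ are \'etale coordinates for $R'$. Hence $R''$ is the strict henselisation of an affine space with coordinates $\xi_1^Q,\xi_i',\alpha,\tau$, and $R=R''[\xi_1]$ is finite and radicial over it.

We have $G=G_0+\sum_iG_i\xi_i$ with all $G_i\in R'$, and $\sum_iG_iv_i=0$. Therefore $G=G_0+\sum_{i\ge2}G_i\xi_i'$ lies in $R''$. Restriction to the line above maps the maximal ideal of $R''$ into $(s^Q)$, so the coefficient of $s^Q$ is a tangent vector to $\operatorname{Spec}R''$. It annihilates $d\tau$ but not $dG$. So the point is mild.
\end{proof}

Condition \eqref{eq:mild} is linear in $\alpha_P$, and it is rarely vacuous. To see this, take $\alpha_P$ to be the coefficient of $t$. If $\tau=1$, the condition then says that $x'(P)$ is one of the finitely many points of $\PP^{n-1}(\F_{Q^2})$. If $\tau=0$, it says that $f/z_x$ or $y/z_x$ vanishes at $P$. So, provided that $f,y\ne0$, we have the following.
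\begin{equation}\label{eq:star}
\parbox{0.85\textwidth}{Unless $P$ lies in a finite set depending only on $x'$, condition \eqref{eq:mild} confines $\alpha_P$ to a proper subspace. In either case the pair $(P,\alpha_P)$ depends on at most $Q$ parameters.}
\end{equation}

Put $Y=\PP(V^n)$ and $\Pi=\PP(V_{ke}^*)$. For an integer $1\le D\le e$, let $\fM\subset\Pi$ be the set of functionals killed by a form of degree at most $D$. It is closed and has dimension at most $2D$. We put $\fm=\Pi\setminus\fM$. These are our major and minor arcs.

\begin{lemma}\label{lem:resid}
There are $\eta>0$ and a closed set $B_0\subset\PP(Z_e)$ of dimension at most $(k-\eta)e$ with the following property. Consider the pairs $([x],[\alpha])\in(Y\setminus B_0)\times\fm$ such that $x$ is not linear and $(x,\alpha,1)$ is a zero of $G$ that is not mild. They form a set of dimension at most $ke-D/(2Q)+o(e)$.
\end{lemma}

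\begin{proof}
Let $\eta_0$ be the constant in Lemma \ref{lem:free}. Let $B_0$ be the closure of the set of non-linear solutions that have $d_x>\eta_0e/3$ or are not $\eta_0$-free. By Lemma \ref{lem:mean}, the solutions with $d_x=d$ have dimension at most $ke-Qd+o(e)$. For $d\le\eta_0e/3$ we apply Lemma \ref{lem:free} to $x'\in Z_{e-d}$. Thus $\dim B_0\le(k-\eta_0/3)e$.

At a zero that is not mild, the derivatives of $G$ with respect to $\alpha$ and $x$ vanish. So $F(x)=0$, and $\alpha$ annihilates $\sum_ux_u^QV$. By \eqref{eq:syz2}, the functional $\alpha$ is killed by $z_x^Q$. In particular $d=d_x>D/Q$.

Fix $x'$. A zero $P$ of $z_x$ of multiplicity $\mu\ge2$, together with $\alpha_P$, contributes $1+Q\mu\le(Q+\frac12)\mu$ parameters. A simple zero contributes at most $Q$, by \eqref{eq:star}. The total dimension is therefore at most
\[
\dim Z_{e-d}+(Q+\tfrac12)d\le ke-d/2+o(e).\qedhere
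\]
\end{proof}

\section{Circle method}\label{sec:circle}

Fix a non-trivial additive character $\psi$ of $\F_q$. By orthogonality,
\[
q^{ke+1}N(e)=\sum_{\alpha\in V_{ke}^*(\F_q)}\ \sum_{x\in V^n(\F_q)}\psi(\alpha(F(x)))=S_{\fM}+S_{\fm}.
\]
Here $S_\fm$ is the contribution of those $\alpha\ne0$ with $[\alpha]\in\fm$, and $S_\fM$ is the rest.

\subsection{Contribution from the major arcs}
For an effective divisor $r$ on $\PP^1_{\F_q}$, put $|r|=q^{\deg r}$. Let $\rho(r)$ be $|r|^{1-n}$ times the number of zeros of $F$ modulo $r$. Define the multiplicative function $A$ by $\rho(r)=\sum_{r'\mid r}A(r')$. If $\deg r\le D$, the functionals killed by $r$ contribute
\begin{equation}\label{eq:killed}
|r|\cdot\#\{x\in V^n(\F_q)\colon r\mid F(x)\}=q^{n(e+1)}\rho(r).
\end{equation}
By Lemma \ref{lem:syl}, these are the $\alpha$ with $r_\alpha\mid r$. Hence $S_\fM=q^{n(e+1)}\sum_{\deg r\le D}A(r)$.

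Put $\rho_v^*=(1-|v|^{-1})|v|^{2-n}\#X(\F_v)$. The Weil conjectures give $\rho^*_v=1+O(|v|^{1-k})$. By Hensel's lemma,
\[
\rho(v^j)=\rho_v^*+|v|^{j-n}\quad(1\le j\le k),\qquad
\rho(v^j)=\rho_v^*+|v|^{-k}\rho(v^{j-k})\quad(j\ge k).
\]
So $A(v)\ll|v|^{1-k}$, while $|A(v^j)|\le|v|^{j-2k}$ for $2\le j\le k$, and $A(v^{j+k})=|v|^{-k}A(v^j)$ for $j\ge1$. It follows that $\sum_r|A(r)||r|^{1/2}$ converges and that $\sum_rA(r)=\fS$. Therefore
\begin{equation}\label{eq:major}
S_\fM=q^{n(e+1)}\big(\fS+O(q^{-D/2})\big).
\end{equation}

We also need to know that $S_\fM$, formed over $\F_{q^\nu}$, is admissible. Let $R_d$ be the sum of \eqref{eq:killed} over all $r$ of degree $d$. Since $\#\PP^j(\F_q)-q\#\PP^{j-1}(\F_q)=1$ for $j\geq 0$, we have $S_\fM=R_D-qR_{D-1}$. Normalise the form $r$ so that its first non-zero coefficient is $1$. Then $q^{-d}R_d$ counts the points on $d+1$ affine varieties given by $F(x)=rr'$. So Lemma \ref{lem:transfer} applies.

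\subsection{Contribution from the minor arcs}
Let $\cH\subset Y\times\Pi$ be the hypersurface $\alpha(F(x))=0$. It is ample, so its complement is affine. Let $j$ be the inclusion of the complement, and put
\[
\cG=Rj_*\Ql,\qquad M=\dim(Y\times\Pi)=3ke+O(1).
\]
Then $\cG$ has level at most $M$. For $L\in\Upsilon$ write $Y_L=\PP(L\otimes V)$. The next lemma is proved in Section \ref{sec:linear}.

\begin{lemma}\label{lem:linear}
There are $\eta>0$ and non-empty closed sets $B_L\subset Y_L$ of dimension at most $(k-\eta)e$ with the following property. If $B\subset Y$ is closed and contains $B_L$, then $H^i_c((Y_L\setminus B)\times\fm,\cG)=0$ for
\[
i>M+\max\Big(\dim B+2D,\ ke-\frac{D}{Q(2Q+3)}\Big)+O(1).
\]
\end{lemma}

Let $B\subset\PP(Z_e)$ be the union of $B_0$, the sets $B_L$, the intersections $Y_L\cap Y_{L'}$ with $L\neq L'$, and all their Galois conjugates. Then $\dim B\le(k-\eta)e$ for some $\eta=\eta(k)\in(0,1)$. We now fix $D=\lfloor\eta e/4\rfloor$, and put
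\[
Y^\circ=Y\setminus\Big(B\cup\bigcup_{L\in\Upsilon}Y_L\Big).
\]
There is a natural map $\Ql\to R^0j_*\Ql$, and the Kummer class of a local equation of $\cH$ gives a map $\mathbb{Q}_{\ell,\cH}(-1)\to R^1j_*\Ql$. Suppose that $([x],[\alpha])\notin\cH$, or that $(x,\alpha,1)$ is mild. By smooth base change, both maps are then isomorphisms at $([x],[\alpha])$, and the higher $R^ij_*\Ql$ vanish there. Let $\Sigma$ be the closure in $Y^\circ\times\fm$ of the set where this conclusion fails. Lemma \ref{lem:resid} gives $\dim\Sigma\le ke-D/(2Q)+o(e)$.

Put $Z^\circ=(Y^\circ\times\fm)\setminus\Sigma$ and $\cH^\circ=\cH\cap Z^\circ$. Lemma \ref{lem:two} controls the cohomology of $\cG$ on $(Y\setminus B)\times\fm$. We excise the disjoint closed subsets $(Y_L\setminus B)\times\fm$ using Lemma \ref{lem:linear}, and then $\Sigma$ using \eqref{eq:level}. Hence there is $\delta_1=\delta_1(k)>0$ such that
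\[
H^i_c(Z^\circ,\cG)=0\qquad\text{for }i>(4k-2\delta_1)e.
\]
In this range, the description of $\cG$ on $Z^\circ$ gives Frobenius-equivariant isomorphisms
\[
H^{i-1}_c(\cH^\circ,\Ql)(-1)\cong H^{i+1}_c(Z^\circ,\Ql).
\]

Keep $e$ fixed for the moment, and allow $\F_q$ to be replaced by any finite extension. We write $O_*$ for an estimate whose constant does not depend on this extension. By Deligne \cite{Deligne}, the eigenvalues of Frobenius on $H^i_c$ of a variety have absolute value at most $q^{i/2}$. The trace formula therefore gives
\[
q\,\#\cH^\circ(\F_q)-\#Z^\circ(\F_q)=O_*\big(q^{(2k-\delta_1)e+1}\big).
\]
The sum of $\psi(\alpha(F(x)))$ over all representatives of a rational point $([x],[\alpha])$ is $(q-1)^2$ on $\cH$ and $-(q-1)$ off $\cH$. So the contribution of $Z^\circ$ to $S_\fm$ is $q-1$ times the last display. The contribution of $\Sigma$ is $O_*(q^{\dim\Sigma+2})$.

The remaining $x$ lie in the cone over $B\cup\bigcup Y_L$, and so satisfy $F(x)=0$. A rational point of $Y_L\setminus B$ forces $L$ to be defined over $\F_q$. So there are $\lambda q^{k(e+1)}+O_*(q^{\dim B+1})$ such $x$, and each contributes $q^{ke+1}+O_*(q^{2D+1})$. After decreasing $\delta_1$, we conclude that
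\begin{equation}\label{eq:minorarcs}
S_\fm-\lambda q^{k(e+1)+ke+1}=O_*\big(q^{(2k-\delta_1)e}\big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We have $S_\fm=q^{ke+1}N(e)-S_\fM$, and $\lambda$ counts the fixed points of Frobenius on the finite set $\Upsilon$. So the left-hand side of \eqref{eq:minorarcs}, formed over $\F_{q^\nu}$, is admissible. By Lemma \ref{lem:transfer}, over $\F_q$ itself it has absolute value at most $C^eq^{(2k-\delta_1)e}$, with $C=C(k)$. Take $q_0=C^{2/\delta_1}$. Together with \eqref{eq:major}, this proves the theorem with $\delta=\min(\delta_1/2,\eta/8)$.
\end{proof}

\section{Manin's conjecture and sums of powers}\label{sec:appl}

\begin{proof}[Proof of Theorem \ref{thm:manin}]
There are $\lambda q^{k(e+1)}+O(q^{(k-1)e})$ linear solutions over $\F_q$. By Theorem \ref{thm:main}, the number of other solutions is $N'(e)=\fS q^{ke+n-1}+O(q^{(k-\delta)e})$. Removing greatest common divisors by M\"obius inversion on $\PP^1$ gives
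\[
(q-1)N_U(e)=N'(e)-(q+1)N'(e-1)+qN'(e-2).
\]
It remains to note that $1-(q+1)q^{-k}+q^{1-2k}=\prod_v(1-|v|^{-k})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:density}]
Take $F=\sum_{i\le k}(x_i^k-x_{k+i}^k)$. By the Cauchy--Schwarz inequality, at least $q^{2k(e+1)}/N(e)$ polynomials are represented. Their proportion is therefore at least $(\fS+\lambda q^{1-k})^{-1}-o(1)$. Finally, $\lambda=O_k(1)$, and the estimate for $\rho_v^*$ gives $\fS=1+O_k(q^{2-k})$.
\end{proof}

\section{Linear spaces}\label{sec:linear}

It remains to prove Lemma \ref{lem:linear}. Fix $L\in\Upsilon$ and coordinates as in \eqref{eq:hyp}, and blow up $Y\times\Pi$ along $Y_L\times\Pi$. The exceptional divisor is
\[
E=\PP(V^k)\times\PP(V^k)\times\Pi,
\]
with points $([f],[y],[\alpha])$. Its projection $\varpi$ to $Y_L\times\Pi$ forgets $y$. Let $\tilde\jmath$ be the inclusion of the complement of $\cH$ in the blow-up, and put $\cN=(R\tilde\jmath_*\Ql)|_E$. Then $\cN$ has level at most $M$, and proper base change gives
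\[
\cG|_{Y_L\times\Pi}=R\varpi_*\cN.
\]
The space of $(f,y,\alpha,\tau)$ with $f,y,\alpha\ne0$ maps smoothly onto a neighbourhood of $E$, by $([f:\tau y],[y],[\alpha])$. In the notation \eqref{eq:G}, the divisor $E$ pulls back to $\tau=0$, and the complement of $\cH$ pulls back to $\tau G\ne0$.

Let $\iota$ be the inclusion of $\{g_0=g_1=0\}$ in $E$. Its complement is a union of two affine varieties, to which Lemma \ref{lem:two} applies. So our task is to bound the support of $\iota^!\cN$.

\subsection{Local analysis}
Let $f=z_f\,\sigma_1\wedge\dots\wedge\sigma_Q\in V^k$ be non-zero, and put $d=d_f$. Define
\[
\cT_f=\Big\{z_f\sum_i\sigma_1\wedge\dots\wedge\dot\sigma_i\wedge\dots\wedge\sigma_Q\colon\dot\sigma_i\in V_{a_i}^k\Big\}\subset V^k.
\]
This space does not depend on the basis of syzygies. We need two of its properties.
\begin{enumerate}
\item[(T1)] Let $W\subset\cO^k$ be the rank $2$ subbundle orthogonal to $\sigma_1,\dots,\sigma_{Q-1}$. Then $\cT_f\supset z_fH^0(W(e-d))$.
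\item[(T2)] If $a_1\ge Qd$, then $z_f^{-1}\cT_f$ meets every residue class modulo $z_f^Q$.
\end{enumerate}
For (T1), the term $i=Q$ defines a surjection $\cO(a_Q)^k\to W(e-d)$. Its kernel $\bigoplus_{i<Q}\cO(a_Q-a_i)$ has no $H^1$. For (T2), all the terms together define a surjection $\bigoplus_i\cO(a_i)^k\to\cO(e-d)^k$, and each $V_{a_i}$ meets every class modulo $z_f^Q$.

\begin{lemma}\label{lem:supp}
Suppose that $\iota^!\cN$ has non-zero stalk at $([f],[y],[\alpha])$. Then $(f,y,\alpha,0)$ is not mild, and
\begin{equation}\label{eq:bad}
M_fy=0,\qquad\alpha\circ M_f=0,\qquad\alpha(\dot f\cdot y^{(Q)})=0\ \text{ for all }\dot f\in\cT_f.
\end{equation}
\end{lemma}

\begin{proof}
At a mild point, the K\"unneth formula shows that $\cN$ is locally a derived direct image from $\{g_0\ne0\}$. Then $\iota^!\cN$ vanishes there. So our point is not mild, and the derivatives of $G$ with respect to $\alpha$ and $y$ vanish at it. This gives the first two conditions in \eqref{eq:bad}. We suppose that the third fails, and show that the stalk is zero.

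\emph{Step 1: $g_1$ is a coordinate independent of $g_0$.} Let $\cC_f$ be the cokernel of $f\colon\cO(-e)\to\cO^k$. These sheaves form a flat family over $V^k\setminus\{0\}$, and $H^1(\cC_f)=0$. Let $\Gamma$ be the scheme of triples consisting of $f_1,f_2\in V^k\setminus\{0\}$ and an isomorphism $\cC_{f_2}\cong\cC_{f_1}$.

Given $f_1$, such a triple amounts to a generating tuple in $H^0(\cC_{f_1})^k$ together with a generator of its kernel. So $\Gamma$ is a $\Gm$-torsor over an open subset of a vector bundle, and the projection to $f_1$ is smooth. The projection to $f_2$ has a section through $(f,f,\mathrm{id})$, and so is smooth there as well. We work near this point.

Let $M_f^0$ be the matrix of $y\mapsto y\cdot f(t^Q)$ in the monomial bases. Raising its entries to the $Q$th power gives $M_f$. Its cokernel is $\operatorname{Ext}^1(\Phi^*\cC_f,\cO(e))$, where $\Phi\colon\PP^1\to\PP^1$ is the map $t\mapsto t^Q$. The same holds in families. Over a local ring, two matrices of the same size with isomorphic cokernels are equivalent. Applying this to $M^0_{f_1}$ and $M^0_{f_2}$ and taking $Q$th powers, we obtain invertible matrices $A_1,A_2$ near our point of $\Gamma$ with
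\[
M_{f_2}A_1=A_2M_{f_1},\qquad dA_1=dA_2=0.
\]
Make the smooth substitution $f=f_2$, $y=A_1y_1$, $\alpha=\alpha_1A_2^{-1}$. Then $g_0=\alpha_1M_{f_1}y_1$ is pulled back from the space $\Xi$ of triples $(f_1,y_1,\alpha_1)$. Along the fibres over $\Xi$ we have $dg_1=\alpha(\dot f_2\cdot y^{(Q)})$.

Every $\dot f\in\cT_f$ occurs as $\dot f_2$ for a vector tangent to the fibre. Indeed, over the dual numbers, $\cC_{f+\epsilon\dot f}$ is an extension of the constant bundle $\bigoplus\cO(a_i)$ by the constant torsion sheaf $\cO/(z_f)$. This extension splits, so the deformation is trivial.

As the third condition in \eqref{eq:bad} fails, the map to $\Xi\times\A^1$ with last coordinate $u=g_1$ is smooth. By smooth base change we may therefore work on $\Xi\times\A^2$, with coordinates $(\xi,u,\tau)$. There $\tilde\jmath$ is the inclusion of the set
\[
\tau\big(g_0(\xi)+\tau^{Q-1}u\big)\ne0.
\]

\emph{Step 2: hyperbolic localisation.} This set is stable under the action $\mu\cdot(\xi,u,\tau)=(\xi,\mu^{1-Q}u,\mu\tau)$ of $\Gm$. The fixed locus is $\Xi$, the attracting locus is $u=0$, and the repelling locus is $\tau=0$. Braden's theorem (\cite[Theorem 1]{Braden}; see \cite{Richarz} for arbitrary characteristic) says that, for an equivariant complex, the following two operations give isomorphic results:
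\begin{itemize}
\item $*$-restriction to the repelling locus, followed by $!$-restriction to the fixed locus;
\item $!$-restriction to the attracting locus, followed by $*$-restriction to the fixed locus.
\end{itemize}
Applied to $R\tilde\jmath_*\Ql$, the first gives the $!$-restriction of $\cN$ to $u=0$. For the second, base change and purity show that the $!$-restriction to $u=0$ is the derived direct image of $\Ql[-2](-1)$ from $\{g_0\ne0\}\times\{\tau\ne0\}$. By the K\"unneth formula, its restriction to $\tau=0$ is a derived direct image from $\{g_0\ne0\}$. A further $!$-restriction to $g_0=0$ therefore gives zero. Thus $\iota^!\cN$ vanishes at the given point.
\end{proof}

\subsection{The exceptional set}

\begin{lemma}\label{lem:exc}
There is $\eta>0$ such that the following holds for all $f\in V^k$ outside a set of dimension at most $(k-\eta)e$. Let $y\ne0$ satisfy $M_fy=0$. Then:
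\begin{enumerate}
\item $x=(f,y)$ is $\eta$-free;
\item every $\alpha$ satisfying \eqref{eq:bad} is killed by $z_f^Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
We treat the two assertions in turn, starting each time with the same reduction. If the assertion fails for every $\eta$, then along a sequence $e\to\infty$ there are irreducible locally closed sets $T$ of counterexamples $f$, with $\eta=o(1)$ and $\dim T\ge ke-o(e)$. We may assume that $d=d_f$ and the syzygy degrees $a_i$ of $f$ are constant on $T$. Lemma \ref{lem:bil} gives $\Delta(f)=o(e)$. Thus $d=o(e)$ and $a_i=e/Q+o(e)$, and the kernel and cokernel of $M_f$ have dimension $o(e)$.

The matrix $M_f^0$ has constant rank on $T$. Choose local frames for its left and right kernels, and raise their entries to the $Q$th power. This gives frames for the left and right kernels of $M_f$ whose derivatives vanish. Fixing $z=z_f$, and the coordinates in these frames of the offending $y$ (and, in (2), of $\alpha$), costs only $o(e)$ dimensions. So we may assume that $z$ is constant on $T$, and that $y$ and $\alpha$ are morphisms on $T$ with zero derivative.

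(1) Here $x=(f,y)$ has a syzygy degree at least $e/Q-o(e)$. By \eqref{eq:syz1} there is $a=e/Q-o(e)$ with the following property. For each $f\in T$, some $\phi\in V_{e+a}^*$ annihilates every $x_uV_a$ but is not killed by $z_x$. The pairing defined by $\phi$ on $V_e\times V_a$ has full rank $a+1$. Otherwise Lemma \ref{lem:syl} would show that $r_\phi$ divides every $x_u$, and hence $z_x$.

Let $(\dot f,\dot\phi)$ be tangent to the variety of such pairs $(f,\phi)$. Choose $u$ with $y_u\neq0$. Since $\dot y=0$, we have $\dot\phi(y_uV_a)=0$, which leaves at most $e$ dimensions for $\dot\phi$. If $\dot\phi=0$, then $\phi(\dot f_iV_a)=0$ for every $i$, which leaves at most $k(e-a)$ dimensions for $\dot f$. Thus
\[
\dim T\le e+k(e-a)=ke-e/Q+o(e),
\]
a contradiction.

(2) By (1), we may assume that $x$ is $\eta_0$-free on $T$, for a fixed $\eta_0>0$. The bundle $W$ of (T1) contains $f/z$. So $f=z(b_1v_1+b_2v_2)$, where the $v_s\in V_{h_s}^k$ form a basis of $W$ and
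\[
h_1\ge h_2,\qquad h_1+h_2=e-d-a_Q=(Q-1)e/Q+o(e).
\]
The space of all tuples $(b_1,b_2,v_1,v_2)$ with these degrees has dimension
\[
2(e-d)+Q(h_1+h_2)+O(1)=ke+o(e).
\]
Hence, for a suitable $(h_1,h_2)$, the tuples arising from $T$ contain a locally closed subvariety $\widetilde T$ of codimension $o(e)$. By (T1) and \eqref{eq:bad}, on $\widetilde T$ we have
\[
\alpha(z\theta\,v_1\cdot y^{(Q)})=0\qquad\text{for all }\theta\in V_{e-d-h_1}.
\]
Differentiate this at a smooth point of $\widetilde T$. Since $z$, $y$ and $\alpha$ have zero derivative, the identity persists when $v_1$ is replaced by any $\dot v_1$ in a subspace of $V_{h_1}^k$ of codimension $o(e)$. So for each $u$, the functional $\alpha(zy_u^Q\,\cdot\,)$ defines a pairing of rank $o(e)$ on $V_{h_1}\times V_{e-d-h_1}$. Both degrees are $\gg e$. By Lemma \ref{lem:syl}, all these functionals are killed by one form $r$ of degree $o(e)$.

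Since $\alpha\circ M_f=0$ as well, $\alpha$ annihilates $rz\sum_ux_u^QV_{e-\deg rz}$, where $u$ now runs over all $n$ coordinates of $x$. As $x$ is $\eta_0$-free, \eqref{eq:syz2} shows that $\alpha$ is killed by $rzz_x^Q$. Hence $\deg r_\alpha=o(e)$. Every non-zero $f_u^Q$ kills $\alpha$, so Lemma \ref{lem:syl} gives $r_\alpha\mid f_u^Q$ for all $u$. Thus $r_\alpha\mid z^Q$, contrary to the choice of $\alpha$.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Lemma \ref{lem:linear}]
Let $\eta_0\le1/Q$ be a constant for which Lemma \ref{lem:exc} holds. Let $B_L$ be the closure in $Y_L$ of the set of $f$ that are exceptional in that lemma or have $\Delta(f)>\eta_0e/3$. By Lemma \ref{lem:bil}, we have $\dim B_L\le(k-\eta_0/4)e$. For $f$ outside $B_L$ we have $Qd_f\le\eta_0e/3$ and $a_1\ge Qd_f$.

Let $j'$ be the inclusion of $\{g_0\ne0\}\cup\{g_1\ne0\}$ in $E$. On $Y_L\times\Pi$ there is a distinguished triangle
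\begin{equation}\label{eq:triangle}
\cK\to\cG\to R\varpi_*Rj'_*j'^*\cN,\qquad\cK=R\varpi_*\iota_*\iota^!\cN.
\end{equation}
The forms $g_0$ and $g_1$ have tridegrees $(Q,1,1)$ and $(1,Q,1)$. So the sets $\{g_0\ne0\}$, $\{g_1\ne0\}$ and their intersection are affine. By Mayer--Vietoris, the third term of \eqref{eq:triangle} has level at most $M+1$. By Lemma \ref{lem:two}, its compactly supported cohomology on $(Y_L\setminus B)\times\fm$ vanishes above degree $M+\dim B+2D+3$.

It also follows that $\cK$ has level at most $M+2$. In view of \eqref{eq:level}, it is enough to show that the support of $\cK$ in $(Y_L\setminus B_L)\times\fm$ has dimension at most $ke-D/(Q(2Q+3))+O(1)$.

Suppose that $\cK$ has non-zero stalk at such a point $([f],[\alpha])$. Then the conclusions of Lemma \ref{lem:supp} hold for some $y\ne0$. Write $z=z_f$ and $d=\deg z$. By Lemma \ref{lem:exc}, the vector $(f,y)$ is $\eta_0$-free and $\alpha$ is killed by $z^Q$. In particular $d>D/Q$. Let $z_1$ be the factor of $z$ made up of those simple zeros $P$ at which $\alpha_P$ is not a multiple of evaluation at $P$, and let $d_1=\deg z_1$. For fixed $d$ and $d_1$ we bound the dimension in two ways.

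First we count pairs $(f,\alpha)$. The vector $f/z$ contributes $k(e-d)+O(1)$ parameters. A zero $P$ of $z$, together with $\alpha_P$, contributes
\begin{itemize}
\item at most $k$ parameters if it is a zero of $z_1$;
\item at most $2\le k-1$ if it is any other simple zero;
\item at most $1+Q\mu\le(k-\frac12)\mu$ if it has multiplicity $\mu\ge2$.
\end{itemize}
So the dimension is at most
\begin{equation}\label{eq:first}
ke-(d-d_1)/2+O(1).
\end{equation}

Next we count triples $(f,y,\alpha)$. Let $P$ be a zero of $z_1$. By (T2), \eqref{eq:local} and \eqref{eq:bad}, we have $y_u(P)^Q\alpha_P(t\theta)=0$ for all $u$ and all polynomials $\theta$. Hence $y(P)=0$. We may therefore write $(f,y)=z_1(\hat f,\hat y)$, where $\hat y\cdot\hat f^{(Q)}=0$. By Lemma \ref{lem:bil}, the pair $(\hat f,\hat y)$ depends on at most $k(e-d_1)+O(1)$ parameters. It determines $z/z_1$, and the part of $\alpha$ supported there contributes at most $Q(d-d_1)$ parameters. Lemma \ref{lem:mild} applies at each zero of $z_1$, with $r=z$ and $\tau=0$. By \eqref{eq:star}, each of these zeros contributes at most $Q$ parameters. So the dimension is also at most
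\begin{equation}\label{eq:second}
ke-d_1+Q(d-d_1)+O(1).
\end{equation}

We use \eqref{eq:first} if $d-d_1\ge2d/(2Q+3)$, and \eqref{eq:second} otherwise. In both cases the dimension is at most $ke-d/(2Q+3)+O(1)$. Since $d>D/Q$, the lemma follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem{Braden} T.~Braden, Hyperbolic localization of intersection cohomology, \emph{Transform. Groups} 8 (2003), 209--216.

\bibitem{BGW1} T.~Browning, J.~Glas and V.~Y.~Wang, Sums of three cubes over a function field, arXiv:2402.07146.

\bibitem{BGW2} T.~Browning, J.~Glas and V.~Y.~Wang, Optimal sums of three cubes in $\F_q[t]$, arXiv:2408.03668.

\bibitem{BMW} T.~Browning, R.~Munshi and V.~Y.~Wang, Beyond the square-root barrier: cubic forms of Perazzo type, arXiv:2604.19045.

\bibitem{BV} T.~Browning and P.~Vishe, Rational points on cubic hypersurfaces over $\F_q(t)$, \emph{Geom. Funct. Anal.} 25 (2015), 671--732.

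\bibitem{Cheng} R.~Cheng, Free curves in Fano hypersurfaces must have high degree, arXiv:2404.17341.

\bibitem{Deligne} P.~Deligne, La conjecture de Weil.~II, \emph{Publ. Math. IH\'ES} 52 (1980), 137--252.

\bibitem{Drinfeld} V.~Drinfeld, On the Grinberg--Kazhdan formal arc theorem, arXiv:math/0203263.

\bibitem{GH} J.~Glas and L.~Hochfilzer, On a question of Davenport and diagonal cubic forms over $\F_q(t)$, arXiv preprint (2022).

\bibitem{HL} M.~Hase-Liu, The asymptotic in Waring's problem over function fields beyond twice the degree, arXiv:2609.11888.

\bibitem{HB} D.~R.~Heath-Brown, The circle method and diagonal cubic forms, \emph{Phil. Trans. R. Soc. Lond. A} 356 (1998), 673--699.

\bibitem{Hooley86} C.~Hooley, On some topics connected with Waring's problem, \emph{J. reine angew. Math.} 369 (1986), 110--153.

\bibitem{HK} C.~Hooley, On the number of points on a complete intersection over a finite field, with an appendix by N.~M.~Katz, \emph{J. Number Theory} 38 (1991), 338--358.

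\bibitem{Hooley97} C.~Hooley, On Hypothesis $K^*$ in Waring's problem, in \emph{Sieve methods, exponential sums, and their applications in number theory}, Cambridge Univ. Press, 1997, 175--185.

\bibitem{IK} A.~Iarrobino and V.~Kanev, \emph{Power sums, Gorenstein algebras, and determinantal loci}, Lecture Notes in Math. 1721, Springer, 1999.

\bibitem{Katz} N.~M.~Katz, Sums of Betti numbers in arbitrary characteristic, \emph{Finite Fields Appl.} 7 (2001), 29--44.

\bibitem{Lee} S.~A.~Lee, Birch's theorem in function fields, arXiv:1109.4953.

\bibitem{LRT} B.~Lehmann, E.~Riedl and S.~Tanimoto, Non-free sections of Fano fibrations, arXiv preprint (2023).

\bibitem{LT} B.~Lehmann and S.~Tanimoto, Geometric Manin's conjecture in characteristic $p$, arXiv:2601.09227.

\bibitem{Peyre} E.~Peyre, Hauteurs et mesures de Tamagawa sur les vari\'et\'es de Fano, \emph{Duke Math. J.} 79 (1995), 101--218.

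\bibitem{Richarz} T.~Richarz, Spaces with $\Gm$-action, hyperbolic localization and nearby cycles, \emph{J. Algebraic Geom.} 28 (2019), 251--289.

\bibitem{Sawin} W.~Sawin, The asymptotic in Waring's problem over function fields via a singular locus in the circle method, arXiv:2412.14053.

\bibitem{Shen} M.~Shen, Rational curves on Fermat hypersurfaces, arXiv:1111.5657.

\bibitem{Wang} V.~Y.~Wang, Sums of cubes and the Ratios Conjectures, arXiv:2108.03398.

\bibitem{Wooley} T.~D.~Wooley, Nested efficient congruencing and relatives of Vinogradov's mean value theorem, \emph{Proc. Lond. Math. Soc.} 118 (2019), 942--1016.

\bibitem{Yam} S.~Yamagishi, The asymptotic formula for Waring's problem in function fields, arXiv:1509.01535.

\end{thebibliography}

\end{document}
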